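\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sp}{\mathbb{S}^2}
\renewcommand{\r}{\mathbf{r}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\U}{\mathbf{U}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}
\title[Maxwell's equations in ellipsoidal coordinates]{Separation of Maxwell's equations in ellipsoidal coordinates and expansions in vector ellipsoidal waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
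We show that the time-harmonic Maxwell equations separate in ellipsoidal coordinates, together with the boundary condition of a perfect conductor, and that the separated solutions are complete. The fundamental solution is expanded in products of internal and external vector ellipsoidal waves. This solves the scattering problem for every perfectly conducting ellipsoid and elliptic disk, at every frequency, by a diagonal series like that of Mie for the sphere. It also gives all modes of an ellipsoidal cavity. For a triaxial ellipsoid the waves are built from solutions of one ordinary differential equation, and they are enumerated by an oscillation theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Let $k>0$. We write the time-harmonic Maxwell equations in the real form
\begin{equation}\label{1:Maxwell}
\curl\E=k\B,\qquad \curl\B=k\E ,
\end{equation}
where $\E$ is the electric field and $-i\B$ is the magnetic field. Since $\E$ determines $\B$, we call $\E$ itself a Maxwell field. The outgoing fundamental solution is the $3\times3$ matrix
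\[
\Gamma(\r,\r'):=\left(I+k^{-2}\nabla_\r\nabla_\r^T\right)\frac{e^{ik\|\r-\r'\|}}{4\pi\|\r-\r'\|}.
\]
In spherical coordinates it has, for $\|\r\|<\|\r'\|$, the classical expansion \cite[Chapter 13]{MorseFesh}
\begin{equation}\label{1:sphere}
\Gamma(\r,\r')=ik\sum_{\ell=1}^\infty\sum_{m=-\ell}^\ell
\left(\U_\ell^m(\r)\,\widetilde\U_\ell^m(\r')^T+k^{-2}\curl\U_\ell^m(\r)\curl\widetilde\U_\ell^m(\r')^T\right).
\end{equation}
Here $\U_\ell^m$ and $\widetilde\U_\ell^m$ are the products of a real, normalized, divergence-free vector spherical harmonic with $j_\ell(k\|\r\|)$ and $h^{(1)}_\ell(k\|\r\|)$, respectively. The internal and the external wave in each term have proportional tangential components on every sphere about the origin. A conducting sphere therefore scatters each internal wave into a multiple of one external wave. This is the basis of Mie's solution \cite{Mie}.

We prove that the same is true for every ellipsoid. For the confocal family
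\begin{equation}\label{1:confocal}
\frac{x_1^2}{s-a_1}+\frac{x_2^2}{s-a_2}+\frac{x_3^2}{s-a_3}=1
\end{equation}
we construct internal waves $\G_n$ and external waves $\HH_n$ such that
\begin{equation}\label{1:main}
\Gamma(\r,\r')=\frac1k\sum_{n=1}^\infty\G_n(\r)\HH_n(\r')^T
\end{equation}
whenever an ellipsoid of the family has $\r$ inside and $\r'$ outside (Theorem \ref{5:t1}). A perfectly conducting ellipsoid of the family scatters $\G_n$ into an explicit multiple of $\HH_n$ (Theorem \ref{6:t1}), and its cavity modes are spanned by internal waves (Theorem \ref{6:t2}). If the $a_j$ are distinct, the covariant components of these waves are products of functions of the ellipsoidal coordinates $s_1,s_2,s_3$ (Theorem \ref{7:t1}). All factors come from solutions of
\begin{equation}\label{1:ode}
\prod_{j=1}^3(s-a_j)\left[w''+\left(\frac12\sum_{j=1}^3\frac1{s-a_j}-\frac1{s-\lambda}\right)w'\right]+\frac{k^2}4(s-\lambda)(s-\mu)w=0,
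\end{equation}
where $\lambda,\mu$ are separation constants. Without the term $1/(s-\lambda)$ this would be the scalar ellipsoidal wave equation \cite[Chapter X]{Arscott}.

For scalar equations, expansions of this type are available in many coordinate systems. Cohl and Volkmer \cite{CV1,CV2} obtained them for Laplace's equation in 5-cyclidic coordinates, and their scheme of internal and external harmonics is our starting point. Flat-ring and bi-cyclide coordinates were treated later in \cite{BCV,ACV}. For Maxwell's equations the classical method generates vector solutions from solutions of the Helmholtz equation. It gives fields adapted to the coordinate surfaces only in cylindrical, spherical and conical systems \cite[Chapter 13]{MorseFesh}. Accordingly, Maxwell's equations are commonly described as non-separable in ellipsoidal and even in spheroidal coordinates.

The electromagnetic problem for ellipsoids was studied as early as 1927 by M\"oglich \cite{Moglich}. Exact series are known for axially symmetric fields on spheroids (Abraham \cite{Abraham}) and for the circular disk (Meixner and Andrejewski \cite{MA}). For general incidence on a spheroid, the usual vector spheroidal wave functions lead to infinite systems of linear equations, even for a perfect conductor \cite{SM,LKL}. For triaxial ellipsoids there are low-frequency expansions \cite{Stevenson}, and cavity frequencies have been computed by perturbing the sphere \cite{KR,Mehl}. We have not found the waves $\G_n,\HH_n$, or the diagonal solution to which they lead, in the literature.

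The separation result closest to ours comes from general relativity. Lunin \cite{Lunin} and Krtou\v s, Frolov and Kubiz\v n\'ak \cite{KFK} separated Maxwell's equations on rotating black hole spacetimes. Their vector potential is the resolvent of a conformal Killing--Yano tensor applied to the gradient of a separated function. Our electric field can be written in a similar way, see \eqref{7:resolvent}, and their ordinary differential equations also have a singular point that depends on a separation constant. Those papers do not treat conducting boundaries or triaxial ellipsoids.

The paper is arranged as follows. In Section 2 we write \eqref{1:Maxwell} as an evolution equation across the confocal ellipsoids. Its coefficients involve only two operators on the unit sphere. In Section 3 we prove that these operators commute, which is the fact on which everything else rests. Internal and external waves are introduced in Section 4, and \eqref{1:main} is proved in Section 5. In Section 6 we solve the scattering and cavity problems. Up to this point the $a_j$ may coincide, so spheroids are included. In Section 7 we separate the two angular variables and prove the oscillation theorem. In Section 8 we show that the local separation also works in 5-cyclidic coordinates.

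\section{Ellipsoidal coordinates}\label{coordinates}
Fix $a_1\le a_2\le a_3$, and set
\[
A:={\rm diag}(a_1,a_2,a_3),\qquad \omega(s):=|(s-a_1)(s-a_2)(s-a_3)|^{1/2},
\]
and $D_s:=(s-A)^{1/2}$ for $s\ge a_3$. Let $\Sp$ be the unit sphere. For $s>a_3$ the surface $\Sigma_s:=D_s\Sp$ is the ellipsoid \eqref{1:confocal}, and we denote its interior by $\Omega_s$. Every ellipsoid is congruent to some $\Sigma_s$ for a suitable $A$. As $s\to a_3$, these ellipsoids shrink to the focal set $K=\Sigma_{a_3}:=D_{a_3}\Sp$. This set is an elliptic disk if $a_2<a_3$, and a segment or a point otherwise.

The map $(\xi,s)\mapsto\r=D_s\xi$ is a diffeomorphism from $\Sp\times(a_3,\infty)$ onto $\R^3\setminus K$. Setting $s=a_3$ on $K$, we obtain a continuous function $s(\r)$ on $\R^3$. A shell is a set $\{d<s(\r)<d'\}$ with $a_3\le d<d'\le\infty$. We also use a variable $t$ with
\begin{equation}\label{2:t}
dt=\frac{ds}{2\omega(s)} .
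\end{equation}

From now on $\nabla$ and $\Div$ are the gradient (or covariant derivative) and the divergence on the round sphere $\Sp$, while $\curl$ acts in $\R^3$. The dot product is bilinear. Let $\Pi$ be the orthogonal projection onto the tangent plane at $\xi$. On this plane we define
\[
JX:=\xi\times X,\qquad MX:=\Pi AX,\qquad \gamma:=s-M .
\]
Then $D_sX\cdot D_sY=\gamma X\cdot Y$. Every symmetric operator $C$ on the tangent plane satisfies
\begin{equation}\label{2:adj}
CJC=(\det C)J,\qquad J^{-1}CJ=\tr C-C .
\end{equation}
The vector $\NN:=\partial\r/\partial t=\omega(s)D_s^{-1}\xi$ is normal to $\Sigma_s$. For tangent vectors $X,Y$ we have
\begin{equation}\label{2:cross}
D_sX\times D_sY=(JX\cdot Y)\NN,\qquad \|\NN\|^2=\det\gamma,\qquad \NN\times D_sX=D_sJ\gamma X .
\end{equation}
The first identity holds because $\omega(s)D_s^{-1}$ is the cofactor matrix of $D_s$. The second follows from it by Lagrange's identity. In the third, both sides are tangent to $\Sigma_s$, and by \eqref{2:adj} both have the product $(\det\gamma)JX\cdot Y$ with $D_sY$. The volume element is $d\r=\det\gamma\,dt\,d\xi$.

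With vector fields $\E,\B$ on a shell we associate tangent fields $e,f$ and functions $E_0,B_0$ on $\Sp$, depending on $s$, by
\[
e:=\Pi D_s\E,\qquad Jf:=\Pi D_s\B,\qquad E_0:=\E\cdot\NN,\qquad B_0:=\B\cdot\NN .
\]
We call $e,f$ the traces. Note that $e(\cdot,s)=0$ if and only if the tangential component of $\E$ vanishes on $\Sigma_s$. The fields are recovered from
\begin{equation}\label{2:recover}
\E=D_s\gamma^{-1}e+\frac{E_0}{\det\gamma}\NN,\qquad \B=D_s\gamma^{-1}Jf+\frac{B_0}{\det\gamma}\NN .
\end{equation}
We now eliminate the normal components from Maxwell's equations, as Marcuvitz and Schwinger \cite{MS} did for waveguides. The result involves the operators
\begin{equation}\label{2:T}
T_1:=M-k^{-2}\nabla\Div,\qquad T_2:=J^{-1}T_1J ,
\end{equation}
which act on tangent fields on $\Sp$ and do not depend on $s$.

\begin{lemma}\label{2:l1}
Smooth fields $\E,\B$ on a shell satisfy \eqref{1:Maxwell} if and only if $kE_0=\Div f$, $kB_0=-\Div Je$, and
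\begin{equation}\label{2:evolution}
\partial_te=k(s-T_1)f,\qquad \partial_tf=-k(s-T_2)e .
\end{equation}
\end{lemma}
\begin{proof}
The one-form $\alpha=\E\cdot d\r$ equals $e\cdot d\xi+E_0\,dt$. For a unit tangent vector $X$ we have
\[
d\alpha(X,JX)=-\Div Je,\qquad d\alpha(\partial_t,X)=(\partial_te-\nabla E_0)\cdot X .
\]
By \eqref{2:cross} these numbers also equal $\curl\E\cdot\NN$ and $\curl\E\cdot D_sJ\gamma X$. Since $\B\cdot D_sJ\gamma X=\gamma f\cdot X$, the equation $\curl\E=k\B$ is equivalent to
\begin{equation}\label{2:first}
kB_0=-\Div Je,\qquad \partial_te=\nabla E_0+k\gamma f .
\end{equation}
Interchanging $\E$ and $\B$ replaces $(e,f)$ by $(Jf,-Je)$. Hence $\curl\B=k\E$ is equivalent to
\[
kE_0=\Div f,\qquad \partial_tJf=\nabla B_0-k\gamma Je .
\]
Substituting for $E_0$ and $B_0$ gives \eqref{2:evolution}.
\end{proof}

\section{Vector surface harmonics}\label{surface}

\begin{thm}\label{3:t1}
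The operators $T_1$ and $T_2$ commute.
\end{thm}
\begin{proof}
Set $L_1:=-\nabla\Div$, $L_2:=J^{-1}L_1J$, and $\tau:=\tr M=\tr A-\xi\cdot A\xi$. By \eqref{2:adj},
\begin{equation}\label{3:split}
T_1=M+k^{-2}L_1,\qquad T_2=\tau-M+k^{-2}L_2 .
\end{equation}
Since $\Div J\nabla=0$, we have $L_1L_2=L_2L_1=0$. The sum $L:=L_1+L_2$ is the Hodge Laplacian. On the unit sphere $L=1-\nabla^2$, where $\nabla^2$ is the trace of the second covariant derivative. From \eqref{3:split} we get
\begin{equation}\label{3:comm}
k^2[T_1,T_2]=[M,L]+[L_1,\tau] .
\end{equation}

We differentiate $MY\cdot Z=AY\cdot Z$ in a tangent direction $X$. The Euclidean derivative of a tangent field $Y$ is $\nabla_XY-(X\cdot Y)\xi$, and $\nabla\tau=-2\Pi A\xi$. This gives
\begin{equation}\label{3:Killing}
2(\nabla_XM)Y=(X\cdot Y)\nabla\tau+(Y\cdot\nabla\tau)X ,
\end{equation}
which is the known fact that $M$ is a special conformal Killing tensor \cite{SV}. Differentiating once more, we see that $\nabla^2M$ is the Hessian of $\tau$. For a tangent field $g$ and an orthonormal frame $X_1,X_2$ it follows that
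\begin{align*}
[M,L]g&=2\sum_i(\nabla_{X_i}M)\nabla_{X_i}g+(\nabla^2M)g\\
&=(\Div g)\nabla\tau+\sum_i(\nabla_{X_i}g\cdot\nabla\tau)X_i+\nabla_g\nabla\tau\\
&=(\Div g)\nabla\tau+\nabla(g\cdot\nabla\tau).
\end{align*}
On the other hand,
\[
[L_1,\tau]g=-\nabla\Div(\tau g)+\tau\nabla\Div g=-(\Div g)\nabla\tau-\nabla(g\cdot\nabla\tau).
\]
Thus the right-hand side of \eqref{3:comm} is zero.
\end{proof}

Let $\sigma_j$ be the reflection in the plane $x_j=0$. A vector field $g$ has parity $\p=(p_1,p_2,p_3)\in\{0,1\}^3$ if
\[
g(\sigma_j\xi)=(-1)^{p_j}\sigma_jg(\xi),\qquad j=1,2,3 .
\]
We put $|\p|:=p_1+p_2+p_3$. A \emph{vector surface harmonic} is a nonzero smooth real tangent field $g$ on $\Sp$ that has a parity and satisfies
\begin{equation}\label{3:eigen}
T_1g=\lambda g,\qquad T_2g=\mu g
\end{equation}
for some $\lambda,\mu\in\R$. In that case $Jg$ is also a vector surface harmonic, with eigenvalues $(\mu,\lambda)$ and parity $(1,1,1)-\p$.

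We write $\langle u,g\rangle:=\int_{\Sp}u\cdot\bar g\,d\xi$. We say that a series of smooth functions converges normally if, for every compact set and every derivative, the maximum norms of the differentiated terms have a finite sum.

\begin{thm}\label{3:t2}
The space of square-integrable tangent fields on $\Sp$ has an orthonormal basis $g_1,g_2,\dots$ of vector surface harmonics. If a tangent field $u(\xi,z)$ is smooth in $\xi$ and in a parameter $z$ from an open subset of $\R^m$, then $\sum_n\langle u(\cdot,z),g_n\rangle g_n(\xi)$ converges normally in $(\xi,z)$ to $u$.
\end{thm}
\begin{proof}
The operator $S:=T_1+T_2=k^{-2}L+\tau$ is real, elliptic and self-adjoint. Its eigenspaces are finite-dimensional, consist of smooth fields, and span a dense subspace. The maps $g\mapsto\sigma_j\,g\circ\sigma_j$ commute with $T_1$ and anticommute with $J$, so they commute with $T_2$. By Theorem \ref{3:t1}, these three maps and $T_1,T_2$ are commuting real symmetric operators on each eigenspace of $S$. We diagonalize them simultaneously.

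We order the basis by the eigenvalues of $S$, which then grow like a multiple of $n$. By elliptic estimates, each $C^j$-norm of $g_n$ grows at most like a power of $n$. Moving powers of $S$ onto $u$ shows that $\langle u,g_n\rangle$ and its $z$-derivatives decay faster than every power of $n$, locally uniformly in $z$.
\end{proof}

We fix such a basis, which depends on $k$ and $A$. Let $\lambda_n,\mu_n$ be the eigenvalues of $g_n$. If $g_n$ has parity $\p$, we set $\nu_n:=|\p|-1$, so that
\begin{equation}\label{3:antipodal}
g_n(-\xi)=(-1)^{\nu_n}g_n(\xi).
\end{equation}

\section{Internal and external vector ellipsoidal waves}\label{waves}
For $e=w(s)g_n$ and $f=v(s)g_n$, equations \eqref{2:evolution} become the radial system
\begin{equation}\label{4:radial}
2\omega(s)w'=k(s-\lambda_n)v,\qquad 2\omega(s)v'=-k(s-\mu_n)w,\qquad s>a_3 .
\end{equation}
Elimination of $v$ leads to \eqref{1:ode}.

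\begin{lemma}\label{4:l1}
For every solution $(w,v)$ of \eqref{4:radial},
\begin{equation}\label{4:field}
w(s)D_s\gamma^{-1}g_n(\xi)+v(s)\frac{\Div g_n(\xi)}{k\det\gamma}\,\NN
\end{equation}
is a Maxwell field on $\R^3\setminus K$ with traces $wg_n$, $vg_n$. Conversely, let $\E$ be a Maxwell field on a shell, with traces $e,f$. Then $(w,v)=(\langle e,g_n\rangle,\langle f,g_n\rangle)$ solves \eqref{4:radial} for every $n$, and $\E$ is the normally convergent sum of the corresponding fields \eqref{4:field}.
\end{lemma}
\begin{proof}
The first statement follows from Lemma \ref{2:l1} and \eqref{2:recover}. For the converse we take inner products of \eqref{2:evolution} with $g_n$ and use the symmetry of $T_1,T_2$. Then we expand $e$ and $f$ by Theorem \ref{3:t2}, with $z=s$, and insert the series in \eqref{2:recover}.
\end{proof}

For large $\rho=\sqrt s$ the system \eqref{4:radial} reads
\[
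\frac{dw}{d\rho}=k(1+O(\rho^{-2}))v,\qquad \frac{dv}{d\rho}=-k(1+O(\rho^{-2}))w .
\]
The error terms are integrable. By variation of constants, every solution differs by $O(\rho^{-1})$ from a solution of the system without error terms, and this correspondence is bijective. In particular, a solution that tends to zero vanishes identically. Let $(W_n,V_n)$ be the solution with
\begin{equation}\label{4:W}
(W_n(s),V_n(s))=i^{-\nu_n}e^{ik\sqrt s}\,(1,i)+O(s^{-1/2})\quad\text{as $s\to\infty$}.
\end{equation}
The system is real and its matrix has trace zero, so we have the Wronskian relation
\begin{equation}\label{4:Wronskian}
W_n\im V_n-V_n\im W_n=\im(\overline{W_n}V_n)=1 .
\end{equation}
Hence $W_n$ has no zeros. If $a_2<a_3$ then $1/\omega$ is integrable at $a_3$. In that case all solutions extend continuously to $s=a_3$, and \eqref{4:Wronskian} holds there as well.

We define the \emph{external vector ellipsoidal wave} $\HH_n$ as the field \eqref{4:field} with $(w,v)=(W_n,V_n)$. A Maxwell field is called outgoing if, with $\hat\r=\r/\|\r\|$,
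\begin{equation}\label{4:outgoing}
(\E,\B)(\r)=\frac{e^{ik\|\r\|}}{\|\r\|}\,(\E_\infty,iJ\E_\infty)(\hat\r)+O(\|\r\|^{-2})\quad\text{as $\|\r\|\to\infty$}
\end{equation}
for a smooth tangent field $\E_\infty$, the far field. This is equivalent to the Silver--M\"uller radiation condition \cite[Section 6.2]{CK}.

\begin{thm}\label{4:t1}
$\HH_n$ is an outgoing Maxwell field on $\R^3\setminus K$ with far field $i^{-\nu_n}g_n$. Every outgoing Maxwell field on $\{s(\r)>d\}$, $d\ge a_3$, has on this set the normally convergent expansion
\begin{equation}\label{4:exterior}
\E=\sum_{n=1}^\infty i^{\nu_n}\langle\E_\infty,g_n\rangle\,\HH_n .
\end{equation}
\end{thm}
\begin{proof}
As $s\to\infty$ we have, uniformly in $\xi$,
\begin{equation}\label{4:large}
\begin{gathered}
D_s=\sqrt s\,(I+O(s^{-1})),\qquad \gamma=s+O(1),\qquad \NN/\det\gamma=O(s^{-1}),\\
\|\r\|=\sqrt s+O(s^{-1/2}),\qquad \hat\r=\xi+O(s^{-1}).
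\end{gathered}
\end{equation}
The first statement now follows from \eqref{2:recover} and \eqref{4:W}. If $\E$ is outgoing, then \eqref{4:outgoing} and \eqref{4:large} give $(e,f)=e^{ik\sqrt s}(\E_\infty,i\E_\infty)+o(1)$. The solution $(\langle e,g_n\rangle,\langle f,g_n\rangle)$ of \eqref{4:radial} must therefore be $i^{\nu_n}\langle\E_\infty,g_n\rangle(W_n,V_n)$, and Lemma \ref{4:l1} gives \eqref{4:exterior}.
\end{proof}

We define the \emph{internal vector ellipsoidal wave} by
\begin{equation}\label{4:G}
\G_n(\r):=\frac{k\,i^{-\nu_n}}{4\pi}\int_{\Sp}e^{ik\r\cdot\eta}g_n(\eta)\,d\eta,\qquad\r\in\R^3 .
\end{equation}

\begin{thm}\label{4:t2}
$\G_n$ is a real Maxwell field on $\R^3$, and $\G_n=\im\HH_n$ on $\R^3\setminus K$. Thus $\G_n$ is the field \eqref{4:field} with $(w,v)=(\im W_n,\im V_n)$. If $a_2<a_3$ and $g_n$ has parity $\p$, then this solution satisfies $v(a_3)=0$ if $p_3=0$, and $w(a_3)=0$ if $p_3=1$.
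\end{thm}
\begin{proof}
$\G_n$ is a superposition of transverse plane waves, and it is real by \eqref{3:antipodal}. The field $k^{-1}\curl\G_n$ is given by \eqref{4:G} with $iJg_n$ in place of $g_n$. For smooth $u$ the method of stationary phase gives
\[
\int_{\Sp}e^{ik\r\cdot\eta}u(\eta)\,d\eta=\frac{2\pi}{ik\|\r\|}\left(e^{ik\|\r\|}u(\hat\r)-e^{-ik\|\r\|}u(-\hat\r)\right)+O(\|\r\|^{-2}).
\]
By \eqref{3:antipodal} and \eqref{4:large}, the traces of $\G_n$ satisfy
\[
e=\sin\left(k\sqrt s-\tfrac\pi2\nu_n\right)g_n+o(1),\qquad f=\cos\left(k\sqrt s-\tfrac\pi2\nu_n\right)g_n+o(1).
\]
By \eqref{4:W} the same is true for $\im\HH_n$. Hence all radial solutions that Lemma \ref{4:l1} assigns to $\G_n-\im\HH_n$ tend to zero. They vanish identically, and so does the difference.

The field $\G_n$ has the parity of $g_n$, and its curl has the opposite parity. If $p_3=1$, the first two components of $\G_n$ vanish on the plane $x_3=0$. Then $D_{a_3}\G_n=0$ on $K$, and $e\to0$ as $s\to a_3$. If $p_3=0$, the same argument applies to $\curl\G_n$ and $f$.
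\end{proof}

For example, let $A=0$, so that $s=\|\r\|^2$. If $Y$ is a spherical harmonic of degree $\ell\ge1$, then $\nabla Y$ satisfies \eqref{3:eigen} with $(\lambda,\mu)=(\ell(\ell+1)/k^2,0)$, and \eqref{4:radial} is the Riccati--Bessel equation for $v$. From $\nabla Y$ and $J\nabla Y$ we recover the waves in \eqref{1:sphere}.

\section{Expansion of the fundamental solution in vector ellipsoidal waves}\label{expansion}

\begin{thm}\label{5:t1}
Let $\r,\r'\in\R^3$ with $s(\r)<s(\r')$. Then
\begin{equation}\label{5:expansion}
\Gamma(\r,\r')=\frac1k\sum_{n=1}^\infty\G_n(\r)\HH_n(\r')^T .
\end{equation}
The series converges normally on the set of all such pairs $(\r,\r')$.
\end{thm}
\begin{proof}
Fix $\r$ and $\q\in\R^3$. The function $\E(\r'):=\Gamma(\r,\r')^T\q$ is an outgoing Maxwell field on $\{s(\r')>s(\r)\}$. Its far field is $\E_\infty(\eta)=(4\pi)^{-1}e^{-ik\r\cdot\eta}\,\Pi\q$. The complex conjugate of \eqref{4:G} shows that
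\[
i^{\nu_n}\langle\E_\infty,g_n\rangle=k^{-1}\G_n(\r)\cdot\q ,
\]
so \eqref{4:exterior} gives \eqref{5:expansion}. The traces of $\E$ on $\Sigma_{s'}$ depend smoothly on $z=(\r,s')$ for $s'>s(\r)$. By Theorem \ref{3:t2} and \eqref{2:recover}, the convergence is normal in both variables.
\end{proof}

Let $d>a_3$. Since $\Gamma(\r,\r')=\Gamma(\r',\r)^T$, termwise integration of \eqref{5:expansion} represents both waves by one surface current on $\Sigma_d$:
\[
k\int_{\Sp}\Gamma(\r,D_d\xi)D_dg_n(\xi)\,d\xi=
\begin{cases}W_n(d)\,\G_n(\r)&\text{if $s(\r)<d$},\\ \im W_n(d)\,\HH_n(\r)&\text{if $s(\r)>d$}.\end{cases}
\]
Theorem \ref{5:t1} also implies that the internal waves are complete.

\begin{thm}\label{5:t2}
Let $d>a_3$. Every Maxwell field $\E$ on $\Omega_d$ has a unique normally convergent expansion $\E=\sum_nc_n\G_n$ on $\Omega_d$. For any $s\in(a_3,d)$,
\begin{equation}\label{5:c}
c_n=W_n(s)\langle f(\cdot,s),g_n\rangle-V_n(s)\langle e(\cdot,s),g_n\rangle .
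\end{equation}
In particular, if $\eta\in\Sp$, $\q\in\C^3$ and $\q\cdot\eta=0$, then
\begin{equation}\label{5:plane}
\q\,e^{ik\r\cdot\eta}=\frac{4\pi}k\sum_{n=1}^\infty i^{\nu_n}(\q\cdot g_n(\eta))\,\G_n(\r),\qquad\r\in\R^3 .
\end{equation}
\end{thm}
\begin{proof}
Let $a_3<d'<d$, $\r\in\Omega_{d'}$ and $\mathbf b\in\R^3$, and put $\mathbf F(\r'):=\Gamma(\r,\r')^T\mathbf b$. The Stratton--Chu formula \cite[Section 6.2]{CK} states that
\[
\mathbf b\cdot\E(\r)=-\int_{\Sp}\big((\NN\times\E)\cdot\curl\mathbf F+(\NN\times\curl\E)\cdot\mathbf F\big)(D_{d'}\xi)\,d\xi .
\]
Inserting \eqref{5:expansion}, we obtain a normally convergent expansion $\E=\sum_nc_n\G_n$ on $\Omega_{d'}$. For any such expansion, Theorem \ref{4:t2} gives
\[
(\langle e,g_n\rangle,\langle f,g_n\rangle)=c_n(\im W_n,\im V_n).
\]
By \eqref{4:Wronskian} this implies \eqref{5:c}. Hence $c_n$ is unique and independent of $d'$. To prove \eqref{5:plane}, we expand the tangent field $\eta\mapsto e^{ik\r\cdot\eta}\,\Pi\mathbf b$ by Theorem \ref{3:t2}, use \eqref{4:G}, and take the dot product with $\q$.
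\end{proof}

\section{The perfectly conducting ellipsoid}\label{conductor}
Let $d\ge a_3$ and $d>a_2$. Then $\Sigma_d$ is an ellipsoid if $d>a_3$, and an elliptic disk if $d=a_3$. Let $U$ be a component of $\R^3\setminus\Sigma_d$. As usual, $H_0(\curl,U)$ is the closure of the smooth fields with compact support in $U$ in the norm $\|\E\|_{\curl}:=\|\E\|_{L^2}+\|\curl\E\|_{L^2}$. A field $\E$ satisfies the \emph{perfect conductor condition} if $\chi\E\in H_0(\curl,U)$ for a cutoff function $\chi$ that equals $1$ near $\Sigma_d$. For an ellipsoid this means that the tangential component of $\E$ vanishes. For the disk it also includes the edge condition of finite energy.

\begin{lemma}\label{6:l1}
If $\E$ is smooth in $U$ near $\Sigma_d$ and satisfies the perfect conductor condition, then $\langle e(\cdot,s),g_n\rangle\to0$ as $s\to d$, for every $n$.
\end{lemma}
\begin{proof}
Since $d>a_2$, we may normalize \eqref{2:t} by $t=0$ at $s=d$. First let $\E$ be any smooth field with compact support in $U$, and put $\B=k^{-1}\curl\E$. By \eqref{2:first},
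\[
\partial_t\langle e,g_n\rangle=-\int_{\Sp}E_0\Div g_n\,d\xi+k\langle\gamma^{1/2}f,\gamma^{1/2}g_n\rangle .
\]
By \eqref{2:adj} and \eqref{2:recover} we have, pointwise,
\[
|E_0|^2\le\|\E\|^2\det\gamma,\qquad \|\gamma^{1/2}f\|^2\le\|\B\|^2\det\gamma .
\]
We integrate from $0$ to $t$ and use $d\r=\det\gamma\,dt\,d\xi$. For small $|t|$ the Cauchy--Schwarz inequality gives
\[
|\langle e,g_n\rangle|\le C|t|^{1/2}\|\E\|_{\curl},
\]
with $C$ independent of $\E$. By approximation this holds for almost all small $t$ for every field in $H_0(\curl,U)$. For the field $\chi\E$ of the lemma, the left-hand side is continuous for small $t\ne0$, and the claim follows.
\end{proof}

Let the incident field $\E^i$ be a Maxwell field on $\Omega_{d'}$ for some $d'>d$. The scattered field $\E^s$ is the outgoing Maxwell field on $\{s(\r)>d\}$ for which $\E^i+\E^s$ satisfies the perfect conductor condition. It is known to exist for every $k>0$; see \cite[Chapter 6]{CK} for smooth obstacles and \cite{BC} for screens. We define the phase shifts
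\[
\delta_n:=-\arg W_n(d).
\]

\begin{thm}\label{6:t1}
If $\E^i=\sum_nc_n\G_n$, then the field scattered by the perfect conductor $\Sigma_d$ is
\begin{equation}\label{6:Mie}
\E^s=-\sum_{n=1}^\infty c_n\frac{\im W_n(d)}{W_n(d)}\,\HH_n=\sum_{n=1}^\infty c_ne^{i\delta_n}\sin\delta_n\,\HH_n .
\end{equation}
The series converges normally in the whole exterior $\{s(\r)>d\}$. For the incident plane wave \eqref{5:plane} the far field is
\begin{equation}\label{6:far}
\E^s_\infty(\xi)=\frac{4\pi}k\sum_{n=1}^\infty e^{i\delta_n}\sin\delta_n\,(\q\cdot g_n(\eta))\,g_n(\xi).
\end{equation}
\end{thm}
\begin{proof}
By Theorem \ref{4:t1}, $\E^s=\sum_nb_n\HH_n$ with $b_n=i^{\nu_n}\langle\E^s_\infty,g_n\rangle$. For $d<s<d'$ the trace $e$ of $\E^i+\E^s$ satisfies
\[
\langle e,g_n\rangle=c_n\im W_n(s)+b_nW_n(s).
\]
This tends to zero as $s\to d$ by Lemma \ref{6:l1}, and $W_n(d)\ne0$ by \eqref{4:Wronskian}. This proves \eqref{6:Mie}. Formula \eqref{6:far} follows from \eqref{5:plane}.
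\end{proof}

A cavity mode of $\Omega_d$, $d>a_3$, is a Maxwell field on $\Omega_d$ that satisfies the perfect conductor condition. We recall that, for each $k>0$, the cavity modes of a smooth bounded domain form a finite-dimensional space.

\begin{thm}\label{6:t2}
The internal waves $\G_n$ with $\im W_n(d)=0$ form a basis of the space of cavity modes of $\Omega_d$. In particular, $k>0$ is an eigenfrequency of $\Omega_d$ if and only if one of the radial functions belonging to this $k$ satisfies $\im W_n(d)=0$.
\end{thm}
\begin{proof}
By Theorem \ref{4:t2} these waves are linearly independent and have vanishing tangential component on $\Sigma_d$. Conversely, let $\sum_nc_n\G_n$ be the expansion of a cavity mode. Lemma \ref{6:l1} gives $c_n\im W_n(d)=0$ for every $n$.
\end{proof}

The basis $g_n$ depends on $k$. For a dielectric ellipsoid, with different wave numbers inside and outside, our expansions hold on both sides but we do not obtain a diagonal solution. The same limitation occurs for the scalar Helmholtz equation.

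\section{Separation of the angular variables}\label{angular}
It remains to determine the vector surface harmonics. If two of the $a_j$ coincide, then $T_1,T_2$ commute with the rotations about an axis, and \eqref{3:eigen} reduces to ordinary differential equations for each azimuthal Fourier mode. We now treat the case $a_1<a_2<a_3$, in which there is no continuous symmetry.

The sphero-conal coordinates $s_1\in(a_1,a_2)$, $s_2\in(a_2,a_3)$ on the octant $Q:=\{\xi\in\Sp:\xi_1,\xi_2,\xi_3>0\}$ are defined by
\[
\xi_j^2=\frac{(s_1-a_j)(s_2-a_j)}{\prod_{l\ne j}(a_l-a_j)} ;
\]
see \cite[Section 2]{CV1}. Together with $s_3:=s$ they are the ellipsoidal coordinates of $\r=D_s\xi$. We introduce $t_i$ by $dt_i=ds_i/(2\omega(s_i))$ and write $\partial_i=\partial/\partial t_i$. Then $Q$ becomes a rectangle in the $(t_1,t_2)$-plane with the metric
\[
(s_2-s_1)(dt_1^2+dt_2^2).
\]
The map $(t_1,t_2)\mapsto\xi$ extends analytically to the plane, and reflection in a side on which $s_i=a_j$ corresponds to $\sigma_j$. The map is a local diffeomorphism except above the four points of $\Sp$ at which $s_1=s_2=a_2$. From $2\,\partial\xi/\partial s_i=(s_i-A)^{-1}\xi$ we get
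\begin{equation}\label{7:M}
M\partial_i\xi=s_i\,\partial_i\xi,\qquad i=1,2 .
\end{equation}

Consider the systems
\begin{equation}\label{7:system}
\partial_iw_i=k(s_i-\lambda)v_i,\qquad \partial_iv_i=(-1)^ik(s_i-\mu)w_i,\qquad i=1,2,3 .
\end{equation}
For $i=3$ this is \eqref{4:radial}, and for each $i$ elimination of $v_i$ gives \eqref{1:ode}. Given a parity $\p$, we impose for $i=1,2$ and at both endpoints $a_j$, $j=i,i+1$, the conditions
\begin{equation}\label{7:bc}
v_i(a_j)=0\quad\text{if $p_j=0$},\qquad w_i(a_j)=0\quad\text{if $p_j=1$}.
\end{equation}
We call $(\lambda,\mu)\in\R^2$ an eigenvalue of parity $\p$ if \eqref{7:system}, \eqref{7:bc} has a nontrivial solution both for $i=1$ and for $i=2$.

\begin{thm}\label{7:t1}
A vector surface harmonic $g$ of parity $\p$ satisfying \eqref{3:eigen} exists if and only if $(\lambda,\mu)$ is an eigenvalue of parity $\p$. It is unique up to a constant factor, and on $Q$ it is given by
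\begin{equation}\label{7:g}
g\cdot d\xi=v_1w_2\,dt_1+w_1v_2\,dt_2,\qquad \Div g=kw_1w_2 .
\end{equation}
The corresponding Maxwell fields \eqref{4:field} are
\begin{equation}\label{7:E}
\E\cdot d\r=v_1w_2w_3\,dt_1+w_1v_2w_3\,dt_2+w_1w_2v_3\,dt_3 .
\end{equation}
\end{thm}
\begin{proof}
For a tangent field $g$ write $g\cdot d\xi=u_1\,dt_1+u_2\,dt_2$. Then $Jg\cdot d\xi=\pm(-u_2\,dt_1+u_1\,dt_2)$, where the sign depends on the orientation. The functions $\phi:=k^{-1}\Div g$ and $\psi:=\pm k^{-1}\Div Jg$ are given by
\begin{equation}\label{7:div}
\partial_1u_1+\partial_2u_2=k(s_2-s_1)\phi,\qquad \partial_2u_1-\partial_1u_2=k(s_2-s_1)\psi .
\end{equation}
Equations \eqref{3:eigen} say that $T_1g=\lambda g$ and $T_1Jg=\mu Jg$. By \eqref{7:M} they are equivalent on $Q$ to
\begin{equation}\label{7:grad}
\begin{aligned}
\partial_1\phi&=k(s_1-\lambda)u_1,&\qquad\partial_2\phi&=k(s_2-\lambda)u_2,\\
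\partial_1\psi&=-k(s_1-\mu)u_2,&\partial_2\psi&=k(s_2-\mu)u_1 .
\end{aligned}
\end{equation}

Suppose that $g$ is a vector surface harmonic. Equality of mixed derivatives gives
\[
(s_1-\lambda)\partial_2u_1=(s_2-\lambda)\partial_1u_2,\qquad -(s_1-\mu)\partial_2u_2=(s_2-\mu)\partial_1u_1 .
\]
Since $s_1\ne s_2$, these equations and \eqref{7:div} determine all derivatives of $u_1,u_2$:
\begin{equation}\label{7:du}
\begin{aligned}
\partial_1u_1&=-k(s_1-\mu)\phi,&\qquad\partial_2u_1&=k(s_2-\lambda)\psi,\\
\partial_1u_2&=k(s_1-\lambda)\psi,&\partial_2u_2&=k(s_2-\mu)\phi .
\end{aligned}
\end{equation}
By \eqref{7:grad} and \eqref{7:du}, the columns of the matrix
\[
Z:=\begin{pmatrix}\phi&u_2\\u_1&\psi\end{pmatrix}
\]
solve \eqref{7:system} for $i=1$, and its rows solve \eqref{7:system} for $i=2$.

Consider the circle $\xi_j=0$. If $p_j=0$, then $\psi$ and the component of $g$ normal to the circle vanish on it. If $p_j=1$, then $\phi$ and the tangential component vanish. Hence the columns and the rows of $Z$ satisfy \eqref{7:bc}. As $Z$ is not identically zero, $(\lambda,\mu)$ is an eigenvalue. For each $i$ the solutions of \eqref{7:system}, \eqref{7:bc} form a one-dimensional space, so $Z$ is a constant multiple of $(w_1,v_1)^T(w_2,v_2)$. This proves \eqref{7:g} and the uniqueness. Formula \eqref{7:E} follows from $e=w_3g$ and $E_0=k^{-1}v_3\Div g$.

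Conversely, let $(\lambda,\mu)$ be an eigenvalue, with real solutions $(w_i,v_i)$. Define $g$ on $Q$ by the first formula in \eqref{7:g}. Then \eqref{7:div} and \eqref{7:grad} hold with $\phi=w_1w_2$ and $\psi=v_1v_2$. Extend $g$ to $\Sp$ with parity $\p$. The function $s_i(t_i)$ is even about an endpoint where $s_i=a_j$. By \eqref{7:bc}, reflection about that endpoint multiplies the continuation of $w_i$ by $(-1)^{p_j}$ and that of $v_i$ by $-(-1)^{p_j}$. Thus the extension of $g$ agrees with its analytic continuation. It is smooth and satisfies \eqref{3:eigen} away from the four exceptional points.

Place the corner $s_1=s_2=a_2$ at $t_1=t_2=0$. There $s_2-s_1$ is comparable to $t_1^2+t_2^2$, and $u_1=u_2=0$ at the corner by \eqref{7:bc}. Hence $\|g\|^2=(u_1^2+u_2^2)/(s_2-s_1)$ is bounded. So $g$ is a bounded solution of $Lg=k^2(\lambda+\mu-\tau)g$ outside a finite subset of a surface. Such a set has capacity zero and is removable, and therefore $g$ is smooth on $\Sp$.
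\end{proof}

The matrix $A+\r\r^T$ has the eigenvalue $s_i$ with eigenvector $\partial_i\r$. Where $\lambda$ is different from $s_1,s_2,s_3$, we may therefore write \eqref{7:E} as
\begin{equation}\label{7:resolvent}
k\E=(A+\r\r^T-\lambda)^{-1}\nabla_\r(w_1w_2w_3).
\end{equation}
This is the form that resembles the ansatz of \cite{Lunin,KFK}.

We now enumerate the eigenvalues. For a nontrivial real solution of \eqref{7:system}, $i=1,2$, write $(w_i,-v_i)=R_i(\sin\theta_i,\cos\theta_i)$ with $R_i>0$ and continuous $\theta_i$. Let $\Theta_i$ be the increment of $\theta_i$ from $a_i$ to $a_{i+1}$. The following is the counterpart of Klein's oscillation theorem.

\begin{thm}\label{7:t2}
Let $\mathbf n=(n_1,n_2)\in\N_0^2$ and $\p\in\{0,1\}^3$ with $2n_1+2n_2+|\p|\ge1$. There is exactly one eigenvalue of parity $\p$ whose solutions satisfy
\begin{equation}\label{7:rotation}
\Theta_i=\frac\pi2\,(2n_i+p_i+p_{i+1}),\qquad i=1,2 .
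\end{equation}
Let $g_{\mathbf n,\p}$ be the corresponding normalized vector surface harmonic. Then the fields $g_{\mathbf n,\p}$ and $Jg_{\mathbf n,\p}$ together form the basis of Theorem \ref{3:t2}, up to order and signs.
\end{thm}
\begin{proof}
Fix $\p$, and consider for arbitrary $\lambda,\mu$ the solutions that satisfy \eqref{7:bc} at the left endpoints. We have
\[
\partial_i\theta_i=k(\lambda-s_i)\cos^2\theta_i-(-1)^ik(\mu-s_i)\sin^2\theta_i ,
\]
and neither $w_i$ nor $v_i$ vanishes on an interval. Hence $\Theta_1$ is strictly increasing in $\lambda$ and in $\mu$, while $\Theta_2$ is strictly increasing in $\lambda$ and strictly decreasing in $\mu$. If $\lambda$ and $\mu$ move in the same direction then $\Theta_1$ changes, and otherwise $\Theta_2$ changes. Thus the map $(\lambda,\mu)\mapsto(\Theta_1,\Theta_2)$ is injective. This proves uniqueness.

For existence we vary $\kappa=k^2$. On fields of parity $\p$, the operators $L+\kappa\tau$, $\kappa\in\R$, have a complete orthonormal system of eigenfields that depend analytically on $\kappa$, as do their eigenvalues \cite[Theorem VII.3.9]{Kato}. The finitely many branches that share an eigenvalue function span a full eigenspace for all but countably many $\kappa$. By Theorem \ref{3:t1} and analyticity, their span is invariant under $L_1+\kappa M$ for all $\kappa$. We diagonalize this operator on the span analytically \cite[Section II.6]{Kato}. We obtain analytic branches of joint eigenfields, complete for every $\kappa$, on which $\Lambda_1:=\kappa\lambda$ and $\Lambda_2:=\kappa\mu$ are analytic also at $\kappa=0$.

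At $\kappa=0$ the pair $(\Lambda_1,\Lambda_2)$ is a joint eigenvalue of $L_1,L_2$. It is therefore $(\ell(\ell+1),0)$ or $(0,\ell(\ell+1))$ with $\ell\ge1$. We call the branch electric or magnetic of degree $\ell$, respectively. In the first case the eigenspace consists of the gradients of the spherical harmonics of degree $\ell$ and parity $\p$. So the number of electric branches of degree $\ell$ equals the number of $\mathbf n\in\N_0^2$ with
\begin{equation}\label{7:degree}
2n_1+2n_2+|\p|=\ell .
\end{equation}

On an electric branch, $\mu=\Lambda_2/\kappa$ is analytic at $\kappa=0$. With $y_i:=-v_i/k$ the system \eqref{7:system} becomes
\[
\partial_iw_i=(\Lambda_1-\kappa s_i)y_i,\qquad \partial_iy_i=-(-1)^i(s_i-\mu)w_i .
\]
This system is continuous in $\kappa\ge0$, and the boundary conditions persist at $\kappa=0$. The increments $\Theta_i$ are multiples of $\pi/2$ and are not affected by the rescaling, so they are constant for $\kappa\ge0$. At $\kappa=0$ the system is Lam\'e's equation
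\[
\partial_i^2w_i=-(-1)^i\ell(\ell+1)(s_i-\mu)w_i ,
\]
with Neumann or Dirichlet conditions according to $\p$. Let $n_i$ be the number of zeros of $w_i$ in $(a_i,a_{i+1})$ at $\kappa=0$. The angle then passes multiples of $\pi$ only upwards, which gives \eqref{7:rotation}.

The classical two-parameter Lam\'e problem has exactly one eigenvalue for given $\mathbf n$ and $\p$, and it belongs to an ellipsoidal harmonic of degree $2n_1+2n_2+|\p|$; see \cite[Chapter IX]{Arscott} and \cite[Chapter XI]{Hobson}. Thus \eqref{7:degree} holds. By Theorem \ref{7:t1}, distinct branches have distinct pairs $(\lambda,\mu)$ for each $\kappa>0$. By the injectivity proved above, distinct electric branches have distinct $\mathbf n$. Counting now shows that every solution $\mathbf n$ of \eqref{7:degree} occurs.

Finally, $J$ interchanges $\Lambda_1$ and $\Lambda_2$ and reverses the parity. By Theorem \ref{7:t1} and analyticity it maps branches to multiples of branches. So it gives a bijection between the electric and the magnetic branches of all parities.
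\end{proof}

The solution of the problems in Section \ref{conductor} is now reduced to ordinary differential equations. For each label $(\mathbf n,\p)$, the two equations \eqref{7:rotation} determine $\lambda$ and $\mu$. The radial system, taken with $(\lambda,\mu)$ and with $(\mu,\lambda)$, then gives two phase shifts. They generalize the electric and magnetic coefficients of Mie.

\section{Maxwell's equations in 5-cyclidic coordinates}\label{cyclidic}
The fact that \eqref{7:E} solves Maxwell's equations does not depend on how $s_i$ is related to $t_i$.

\begin{thm}\label{8:t1}
Let $s_1(t_1)<s_2(t_2)<s_3(t_3)$ be smooth functions, and let $*$ be the Hodge operator of the metric
\begin{equation}\label{8:metric}
\sum_{i=1}^3\prod_{j\ne i}|s_i-s_j|\,dt_i^2
\end{equation}
with the orientation $dt_1\wedge dt_2\wedge dt_3$. For any $\lambda,\mu$ and any solutions of \eqref{7:system}, the forms
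\begin{align*}
\alpha&:=v_1w_2w_3\,dt_1+w_1v_2w_3\,dt_2+w_1w_2v_3\,dt_3,\\
\beta&:=-w_1v_2v_3\,dt_1+v_1w_2v_3\,dt_2-v_1v_2w_3\,dt_3
\end{align*}
satisfy $d\alpha=k\,{*\beta}$ and $d\beta=k\,{*\alpha}$.
\end{thm}
\begin{proof}
For a cyclic permutation $(i,j,l)$ of $(1,2,3)$ we have $*dt_l=|s_i-s_j|\,dt_i\wedge dt_j$. By \eqref{7:system}, the coefficients of $\alpha$ and $\beta$ satisfy
\begin{align*}
\partial_1\alpha_2-\partial_2\alpha_1&=k(s_1-s_2)v_1v_2w_3,&\partial_1\beta_2-\partial_2\beta_1&=k(s_2-s_1)w_1w_2v_3,\\
\partial_2\alpha_3-\partial_3\alpha_2&=k(s_2-s_3)w_1v_2v_3,&\partial_2\beta_3-\partial_3\beta_2&=k(s_3-s_2)v_1w_2w_3,\\
\partial_3\alpha_1-\partial_1\alpha_3&=k(s_3-s_1)v_1w_2v_3,&\partial_3\beta_1-\partial_1\beta_3&=k(s_3-s_1)w_1v_2w_3 .
\end{align*}
These are the required six equations.
\end{proof}

Let $s_1,s_2,s_3$ now be the 5-cyclidic coordinates of \cite{CV1,CV2}, with parameters $a_0<a_1<a_2<a_3$, and define $t_i$ by \eqref{2:t} with $\omega(s)=\prod_{j=0}^3|s-a_j|^{1/2}$. The scale factors in \cite[Section 4]{CV1} show that \eqref{8:metric} equals $\varepsilon^2\|d\r\|^2$, where $\varepsilon(\r):=2/(1+\|\r\|^2)$. Theorem \ref{8:t1} therefore gives separated solutions of
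\[
\curl\E=k\varepsilon\B,\qquad\curl\B=k\varepsilon\E .
\]
These are the equations of Maxwell's fish-eye medium with equal permittivity and permeability. This last statement is local, and we make no claim of completeness for it.

\end{document}
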